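\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\prob}{\mathbb{P}}
\DeclareMathOperator{\expval}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Prevalent continuous maps and finitude of attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every continuous self-map of a compact manifold, in the sense of prevalence, has finitely many physical measures, whose basins cover almost all of the manifold. The measures have H\"older densities, mix exponentially fast up to a finite period, and are stochastically stable. The same holds in $C^\alpha$ for each $\alpha<1$, which answers Palis' finitude question in every H\"older class below Lipschitz.
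\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper describes the long-term behavior of almost every continuous map of a compact manifold into itself. (The dynamical notions and the meaning of ``almost every'' are recalled in Section~\ref{S:def}.) Palis \cite{P00, P05} conjectured that a typical dynamical system has finitely many attractors, that these carry physical measures whose basins cover almost all of the phase space, and that this picture is stable under small noise. He stated the conjecture for $C^r$ systems with $r\geq 1$. Positive results assume dimension one or some hyperbolicity, as in the theorems of Lyubich \cite{Ly} and Tsujii \cite{Ts}, or they add fresh noise at each step, as in \cite{Ar, BNNT}. Baire category points the other way \cite{Ne, Be}.

Abdenur and Andersson \cite{AA} took up the question for continuous maps. They proved that a Baire generic continuous map has no physical measure at all. The measure theoretic form of the question, in which ``typical'' means prevalent \cite{Ch, HSY, HK}, has to our knowledge remained open even for continuous maps of the interval. We answer it positively, for continuous maps and for $\alpha$-H\"older maps with any $\alpha<1$, in every dimension and with no hypothesis on the dynamics. We make no claim about $r\geq 1$.

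The main idea comes from the construction of a random continuum by Kiss and Solecki \cite{KS}. By a formula of Curien and Konstantopoulos \cite{CK}, a composition of $k$ independent Brownian motions takes an interval of length $t$ to one whose length is, in distribution, $t^{2^{-k}}$ times a factor of order one. So each step is a contraction on the logarithmic scale. Kiss and Solecki combine this contraction with estimates that hold at all dyadic scales simultaneously. They conclude that the iterated images of an interval forget the interval and converge to a canonical limit.

We replace intervals by probability densities, and we measure the scale of a density by its H\"older norm. If $L$ is the operator that pushes densities forward by a prevalent map $f$, then we show that
\begin{equation}\label{E:idea}
\log \|L\varphi\|_\eta\leq \lambda \log\|\varphi\|_\eta + C
\end{equation}
for all $\eta$-H\"older densities $\varphi$, with some $\eta>0$ and $\lambda<1$. Thus the initial scale is again forgotten. All densities are drawn to one compact set, which leaves room for only finitely many attractors.

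The obstacle is that one map is used at every step, so the independence between steps on which \cite{KS} relies is absent. Moreover, prevalence forces us to perturb an arbitrary map by a random field that may be smoother than the map itself. We use independence between the \emph{scales} of the perturbation, and we prove an estimate that holds for all densities at once and can therefore be iterated.

Theorem~\ref{T:main} states the outcome. In Section~\ref{S:further}, we show that it also applies to a single Brownian path composed with itself, that for continuous maps the invariant densities are $C^\infty$, and that they are found by Ulam's approximation scheme.

Besides \cite{KS}, we draw on Berman's principle that rough functions have regular occupation densities; see \cite{GH}, and \cite{BDE, GG} for prevalent versions. Those results concern a single application of a map. The passage from compactness to ergodic properties is classical, and we use it in the form given in \cite{LLY}.

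\section{Basic definitions}\label{S:def}

Throughout, $M$ is a compact connected smooth Riemannian manifold of dimension $d\geq 1$, possibly with boundary, and $m$ is its normalized volume. The closed ball $B(x,t)$ has measure at most $Ct^d$, and at least $ct^d$ if $t\leq 1$. The letters $c$ and $C$ denote positive constants that may change from line to line. For $0<\beta<1$, the space $C^\beta$ of functions on $M$ has the norm
\[
\|\varphi\|_\beta=\|\varphi\|_\infty+[\varphi]_\beta,\quad\hbox{where }\;
[\varphi]_\beta=\sup_{x\neq x'}\frac{|\varphi(x)-\varphi(x')|}{\dist(x,x')^\beta}.
\]
A {\bf density} is a non-negative function with integral $1$.

We fix finite Borel partitions $\cP_n$, $n\geq 1$, of $M$, each refining the previous one, such that
\[
\diam Q\leq C2^{-n}\;\hbox{ and }\; m(Q)\geq c2^{-nd}\;\hbox{ for }Q\in\cP_n.
\]
(Triangulate $M$, cut the simplices into bi-Lipschitz cubes, and subdivide dyadically.) Their elements are called {\bf cells}. Let $V_n$ be the space of functions constant on each cell of $\cP_n$, and let $E_n\colon L^1(m)\to V_n$ be averaging over these cells.

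Let $f\colon M\to M$ be continuous. The {\bf basin} of a probability measure $\mu$ is the set of all $x$ for which $\frac1k\sum_{i<k}\delta_{f^i(x)}$ converges weakly to $\mu$. The measure is {\bf physical} if its basin has positive measure $m$. If $f_*m\ll m$, the {\bf transfer operator} $L$ on $L^1(m)$ is defined by $f_*(\varphi m)=(L\varphi)m$. It is a {\bf Markov operator}, that is, it is linear and takes densities to densities. In particular, it does not increase the $L^1$ norm.

A {\bf small noise} is a family of Markov operators
\[
K_\varepsilon\varphi(z)=\int k_\varepsilon(y,z)\varphi(y)\,dm(y),\quad \varepsilon>0,
\]
such that each kernel $k_\varepsilon$ is Lipschitz, the operators are uniformly bounded on each $C^\beta$, and $K_\varepsilon\varphi\to\varphi$ uniformly as $\varepsilon\to0$ for continuous $\varphi$. Examples are the heat semigroup at small times on a closed manifold and convolution with a rescaled smooth bump on a torus. A measure is {\bf $\varepsilon$-stationary} if it is stationary for the Markov chain with transition density $k_\varepsilon(f(x),\cdot)$.

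A subset of a complete metric abelian group is {\bf Haar null} if it is contained in a Borel set all of whose translates are null for a single compactly supported Borel probability measure. Haar null sets have empty interior and are closed under countable unions; see \cite{Ch, HSY}. To apply this notion to self-maps of $M$, fix
\[
G=\R^N\hbox{ or }\T^N,\quad\hbox{an open set }U\subseteq G,\quad\hbox{a smooth submersion }\pi\colon U\to M\setminus\partial M.
\]
Let $0\leq\alpha<1$, where $C^0$ means continuous. We say that a {\bf prevalent $C^\alpha$ map of $M$} has a property if
\[
\{F\in C^\alpha(M,G)\mid F(M)\subseteq U\hbox{ and }\pi\circ F\hbox{ fails the property}\}
\]
is Haar null in the group $C^\alpha(M,G)$. Our results hold for every choice of $(G,U,\pi)$. For $M=\T^d$, one takes $G=U=M$ and $\pi={\rm id}$, and gets the intrinsic notion in the group $C^\alpha(\T^d,\T^d)$. For an interval or a ball in $\R^d$, one takes $U$ to be its interior. For any closed $M\subseteq\R^N$, one takes a tubular neighborhood and its retraction onto $M$.

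We will use the following two results.

\smallskip
\noindent{\bf The Lasota--Li--Yorke theorem} \cite{LLY}. Let $L$ be a Markov operator. Assume that there is a compact set $\mathcal K\subseteq L^1(m)$ such that the $L^1$ distance from $L^k\varphi$ to $\mathcal K$ tends to $0$ for each density $\varphi$. Then there are densities $g_1,\dots,g_q$ with $g_ig_j=0$ for $i\neq j$, a permutation $\sigma$ with $Lg_i=g_{\sigma(i)}$, and bounded linear functionals $\gamma_i$ on $L^1(m)$ such that
\begin{equation}\label{E:lly}
\Big\|L^k\Big(\varphi-\sum_i\gamma_i(\varphi)g_i\Big)\Big\|_{L^1}\to0\;\hbox{ for each }\varphi\in L^1(m).
\end{equation}

\noindent{\bf McDiarmid's inequality} \cite{Mc}. Let $Z$ be a function of finitely many independent random variables. If changing the $i$-th variable changes $Z$ by at most $b_i$, then $\prob(Z>\expval Z+t)\leq\exp(-2t^2/\sum_ib_i^2)$ for $t>0$.

\section{The theorem and its proof}\label{S:proof}

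We begin with the property of a map that drives the argument. Let $0<\eta<1<\theta$, and write $n'=\lceil\theta n\rceil$. A continuous map $f\colon M\to M$ is {\bf spreading}, with exponents $\eta$ and $\theta$, if there is $C$ such that $f_*m\leq Cm$ and, for all $n\geq1$ and $\varphi\in V_{n'}$, the function $L\varphi$ has a continuous version with
\begin{equation}\label{E:spread}
|L\varphi(y)-L\varphi(y')|\leq C2^{-\eta n}\|\varphi\|_\infty\;\hbox{ whenever }\dist(y,y')\leq2^{-n}.
\end{equation}
So a function that is constant at scale $\delta$ is sent to one that is nearly constant at the much larger scale $\delta^{1/\theta}$. Since the spaces $V_n$ increase, \eqref{E:spread} also holds for the same $\varphi$ and all larger $n$. In particular, $L\varphi\in C^\eta$.

\begin{theorem}\label{T:main}
Let $0\leq\alpha<1$. A prevalent $C^\alpha$ map of $M$ is spreading, and each spreading map $f$ has the following properties.
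\begin{enumerate}
\item[(i)] There are finitely many physical measures. They are ergodic and have H\"older continuous densities. Almost every point of $M$ lies in the basin of one of them and has the support of that measure as its $\omega$-limit set.

\item[(ii)] Each physical measure is the average of probability measures $\nu_1,\dots,\nu_p$ that are permuted cyclically by $f$ and satisfy, for some $C$ and $\tau<1$,
\[
\Big|\int (u\circ f^{pk})\,v\,d\nu_i-\int u\,d\nu_i\int v\,d\nu_i\Big|\leq C\tau^k\|u\|_\infty\|v\|_{\rm Lip}
\]
for all $k$, all bounded Borel $u$, and all Lipschitz $v$.

\item[(iii)] The support $A_i$ of $\nu_i$ is a continuum and is the closure of its interior. For each compact $J\subseteq A_i$ with non-empty interior, $\lim_kf^{pk}(J)=A_i$ in the Hausdorff metric.

\item[(iv)] For each small noise, the $\varepsilon$-stationary measures have densities. As $\varepsilon\to0$, their uniform distance to the convex hull of the densities of the physical measures tends to $0$.
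\end{enumerate}
\end{theorem}

By (i) and (iii), the supports of the physical measures are finitely many transitive attractors that together attract almost every point. Point (iv) is a strong form of stochastic stability as defined in \cite{AlA}. As Haar null sets have empty interior, the theorem also gives $C^\alpha$ density of the maps with these properties.

The measure that witnesses prevalence is the law of the following random field. Fix $H$ with $\alpha<H<1$. For $j\geq1$, let $\Gamma_j$ be a maximal $2^{-j}$-separated subset of $M$, and for $z\in\Gamma_j$ put
\[
\psi_{j,z}(x)=\min\bigl(1,\max(0,\,2-2^j\dist(x,z))\bigr).
\]
For given $j$ and $x$, at least one of the numbers $\psi_{j,z}(x)$ equals $1$, and at most $C$ of them are non-zero. Let $\xi_{j,z}$ be independent random vectors in $\R^N$ with a common smooth density $\chi$ supported in the unit ball. Set
\begin{equation}\label{E:X}
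X=\sum_{j\geq1}X_j,\quad\hbox{where }\;X_j=2^{-Hj}\sum_{z\in\Gamma_j}\psi_{j,z}\,\xi_{j,z}.
\end{equation}
The field $X_j$ is bounded by $C2^{-Hj}$ and has Lipschitz constant at most $C2^{(1-H)j}$. Hence $X$ and all the fields $X-X_j$ have $C^H$ norm bounded by a deterministic constant. Also, the series converges in $C^\alpha$ uniformly in the coefficients, so the law of $X$ has compact support in $C^\alpha(M,\R^N)$. If $G=\T^N$, we reduce $X$ modulo $\mathbb Z^N$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
The argument rests on two claims, whose proofs are postponed to its end. The first one is probabilistic. Its range for $H$ is non-empty since $\alpha(2-\alpha)<1$.

\begin{claim}\label{C:random}
Let $\alpha<H<1/(2-\alpha)$. There are $\eta$ and $\theta$ such that, for each $F\in C^\alpha(M,G)$, almost surely on the event $(F+X)(M)\subseteq U$, the map $\pi\circ(F+X)$ is spreading with exponents $\eta$ and $\theta$.
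\end{claim}

\begin{claim}\label{C:contract}
Let $f$ be spreading with exponents $\eta$ and $\theta$. Put $s=\eta/\theta$ and $\lambda=(d+s)/(d+\eta)<1$. There is $C_1\geq1$ such that, for $T=L$ and for $T=LE_k$ with any $k\geq 1$,
\begin{align}
\|T\varphi\|_\eta&\leq C_1\|\varphi\|_s\;\hbox{ for all }\varphi\in C^s,\label{E:gain}\\
\|T\varphi\|_\eta&\leq C_1\|\varphi\|_\eta^\lambda\;\hbox{ for all densities }\varphi\in C^\eta.\label{E:contract}
\end{align}
\end{claim}

The set of maps that are spreading with given $\eta$, $\theta$, and $C$ is closed under uniform limits. Indeed, if $f_l\to f$ uniformly, then $(f_l)_*(\varphi m)\to f_*(\varphi m)$ weakly, and for $\varphi\in V_{n'}$ the densities of these measures are uniformly bounded and equicontinuous. Taking the union over $C\in\N$, we see that being spreading with given exponents is a Borel condition. So Claim~\ref{C:random} shows that a prevalent $C^\alpha$ map is spreading.

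Now let $f$ be any spreading map. Iterating \eqref{E:contract}, we get
\begin{equation}\label{E:forget}
\|L^k\varphi\|_\eta\leq C_1^{1/(1-\lambda)}\,\|\varphi\|_\eta^{\lambda^k}
\end{equation}
for each density $\varphi\in C^\eta$. Thus, for large $k$, the function $L^k\varphi$ belongs to the set $\mathcal K$ of all densities with $C^\eta$ norm at most $2C_1^{1/(1-\lambda)}$. This set is compact in $L^1(m)$. Every density is an $L^1$ limit of densities from $C^\eta$, and $L$ does not increase distances in $L^1(m)$. So the Lasota--Li--Yorke theorem applies. Let $g_i$, $\sigma$, and $\gamma_i$ be given by it. Each $g_i$ is periodic under $L$, hence it lies in $\mathcal K$. The sets $O_i=\{g_i>0\}$ are therefore open and pairwise disjoint.

Next, we improve the convergence in \eqref{E:lly}. Since $\eta>s$, inequality \eqref{E:gain} shows that $L$ is a compact operator on the complex space $C^s$. The subspace
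\[
\mathcal N=\{\varphi\in C^s\mid \|L^k\varphi\|_{L^1}\to0\}
\]
is closed and invariant, and $L$ has no eigenvalue of modulus at least $1$ on it. By compactness, the spectral radius of $L$ on $\mathcal N$ is less than $1$. The map $\varphi\mapsto\varphi-\sum_i\gamma_i(\varphi)g_i$ is bounded from $C^s$ to $\mathcal N$. Hence there is $\tau<1$ with
\begin{equation}\label{E:exp}
\Big\|L^k\varphi-\sum_i\gamma_i(\varphi)g_{\sigma^k(i)}\Big\|_s\leq C\tau^k\|\varphi\|_s\;\hbox{ for }\varphi\in C^s.
\end{equation}
Integration gives $\sum_i\gamma_i(\varphi)=\int\varphi\,dm$. Suppose that $|\varphi|$ is bounded by a multiple of $g_i$. Then $L^k\varphi$ vanishes outside $O_{\sigma^k(i)}$, so $\gamma_j(\varphi)=0$ for $j\neq i$. If $p$ is the length of the cycle of $\sigma$ through $i$, we obtain, for such $\varphi\in C^s$,
\begin{equation}\label{E:local}
\Big\|L^{pk}\varphi-\Big(\int\varphi\,dm\Big)g_i\Big\|_\infty\leq C\tau^k\|\varphi\|_s.
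\end{equation}

\smallskip
\noindent{\em Proof of (i) and (ii).} Put $\nu_i=g_im$. Applying \eqref{E:local} to $\varphi=vg_i$ and integrating against $u$ gives the inequality in (ii). In particular, $\nu_i$ is ergodic for $f^p$. Thus, for each cycle of $\sigma$, the average $\mu$ of the $\nu_i$ over the cycle is invariant and ergodic for $f$. By Birkhoff's theorem, $m$-almost every point of $O_i$, for $i$ in the cycle, is in the basin of $\mu$. So $\mu$ is physical.

Let $O=\bigcup_iO_i$. By \eqref{E:exp},
\[
m(f^{-k}(O))=\int_OL^k1\,dm\to1.
\]
Preimages of null sets are null. It follows that almost every $x$ has an iterate that lies both in the support and in the basin of one of the measures $\mu$. Then $x$ is in this basin. The support of $\mu$ is closed and forward invariant, so it is the $\omega$-limit set of $x$. Basins of distinct measures are disjoint, so there are no other physical measures.

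\smallskip
\noindent{\em Proof of (iii).} The set $A_i$ is the closure of $O_i$, and $f^p(A_i)=A_i$ since $\nu_i$ is invariant under $f^p$. The interior of $J$ meets $O_i$, so there is a Lipschitz density $\varphi$ with compact support in $J\cap O_i$. The function $L^{pk}\varphi$ vanishes outside $f^{pk}(J)$. Hence \eqref{E:local} gives
\[
\{g_i>C\tau^k\|\varphi\|_s\}\subseteq f^{pk}(J)\subseteq A_i,
\]
and the convergence follows. Taking $J$ to be a small ball, we see that $A_i$ is a limit of continua, so it is a continuum.

\smallskip
\noindent{\em Proof of (iv).} An $\varepsilon$-stationary measure has a Lipschitz density $h_\varepsilon$, because $k_\varepsilon$ is Lipschitz, and $h_\varepsilon=K_\varepsilon Lh_\varepsilon$. By \eqref{E:contract}, we have $\|h_\varepsilon\|_\eta\leq C\|h_\varepsilon\|_\eta^\lambda$ with $C$ independent of $\varepsilon$. So all these densities form a bounded set in $C^\eta$, which is precompact in the uniform norm. Let $h$ be a uniform limit of such densities along a sequence $\varepsilon\to0$. Then
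\[
h_\varepsilon-Lh=K_\varepsilon L(h_\varepsilon-h)+(K_\varepsilon Lh-Lh)\to0\;\hbox{ in }L^1(m),
\]
so $Lh=h$. By \eqref{E:lly}, $h$ is a linear combination of the $g_i$. Its coefficients are non-negative, have sum $1$, and are constant on the cycles of $\sigma$. This proves (iv).

\smallskip
We turn to the claims, starting with the deterministic one.

\begin{proof}[Proof of Claim~\ref{C:contract}]
Since $f_*m\leq Cm$, the operator $L$ is bounded on $L^\infty(m)$. For $\varphi\in C^s$, the function $L\varphi$ is thus a uniform limit of the continuous functions $LE_k\varphi$. So it is enough to prove \eqref{E:gain} for $T=LE_k$, with a constant independent of $k$.

We have $\|T\varphi\|_\infty\leq C\|\varphi\|_\infty$, which also takes care of pairs of points at distance greater than $1/2$. Let $2^{-n-1}<\dist(y,y')\leq2^{-n}$ with $n\geq1$. Write $E_k\varphi=\varphi_1+\varphi_2$, where $\varphi_1=E_{\min(k,n')}\varphi\in V_{n'}$. Then
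\[
\|\varphi_2\|_\infty\leq C2^{-sn'}\|\varphi\|_s\leq C2^{-\eta n}\|\varphi\|_s.
\]
We apply \eqref{E:spread} to $\varphi_1$ and the $L^\infty$ bound to $\varphi_2$. This gives $|T\varphi(y)-T\varphi(y')|\leq C2^{-\eta n}\|\varphi\|_s$, and \eqref{E:gain} follows.

Let $\varphi$ be a density, and put $D=\|\varphi\|_\eta\geq1$. Let $0<t\leq1$. Comparing $\varphi$ with its averages over balls of radius $t$, we get $\|\varphi\|_\infty\leq Ct^{-d}+Dt^\eta$. Treating separately the pairs of points at distance at most $t$ and greater than $t$, we then get
\[
\|\varphi\|_s\leq C\bigl(t^{-d-s}+Dt^{\eta-s}\bigr).
\]
The choice $t=D^{-1/(d+\eta)}$ yields $\|\varphi\|_s\leq CD^\lambda$. So \eqref{E:contract} follows from \eqref{E:gain}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{C:random}]
{\em The scales.} Since $H<1/(2-\alpha)<1$, we can choose $\kappa$ with
\[
\max\Bigl(2-\alpha,\,\frac{2}{1+H}\Bigr)<\kappa<\frac1H.
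\]
Choose $\theta\in(1,\kappa)$ with $1+\theta(1-\alpha)<\kappa$, and then $\eta>0$ with
\[
3\eta<\min\bigl(1-H\kappa,\;\kappa-1-\theta(1-\alpha),\;\kappa(1+H)-2\bigr).
\]
Given $n$, put
\[
\rho=2^{-n},\quad\delta=2^{-n'},\quad j=\lceil\kappa n\rceil,\quad r=2^{-j},\quad a=r^H.
\]
Here $\rho$ and $\delta$ are the sizes of cells in the range and in the domain. The numbers $r$ and $a$ are the wavelength and the amplitude of $X_j$. For large $n$, we have $r\leq\delta\leq\rho\leq a\leq\delta^\alpha$ and
\begin{equation}\label{E:scales}
\frac{\rho}{a}\leq C\rho^{3\eta},\qquad\frac{\delta^{\alpha-1}r}{\rho}\leq C\rho^{3\eta},\qquad\frac{ra}{\rho^2}\leq C\rho^{3\eta}.
\end{equation}

Fix $F$. Exhausting $U$ by compact sets, it suffices to work on the event $\Omega_0=\{(F+X)(M)\subseteq U_0\}$ for a fixed compact $U_0\subseteq U$. Write $f=\pi\circ(F+X)$, and define, for cells $R$ and $Q$,
\[
w(R,Q)=\frac{m(Q\cap f^{-1}(R))}{m(R)}\quad\hbox{and}\quad S_n=\max_{R\in\cP_n}\frac{m(f^{-1}(R))}{m(R)}.
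\]
We will prove that, almost surely on $\Omega_0$, for all large $n$ and all $R,R'\in\cP_n\cup\cP_{n+1}$ at distance at most $2^{-n}$ from each other,
\begin{equation}\label{E:key}
\sum_{Q\in\cP_{n'}}|w(R,Q)-w(R',Q)|\leq CS_n2^{-\eta n}.
\end{equation}
Until \eqref{E:key} is established, all constants are deterministic and independent of $n$.

\smallskip
\noindent{\em Conditioning on all scales but one.} Choose compact sets $U_1,U_2\subseteq U$ with $U_0\subseteq{\rm int}\,U_1$ and $U_1\subseteq{\rm int}\,U_2$. Let $n$ be large, and put $Y=F+X-X_j$. Since $|X_j|\leq Ca$, we have $Y(M)\subseteq U_1$ on $\Omega_0$. Condition on all $\xi_{l,z}$ with $l\neq j$, and assume only that $Y(M)\subseteq U_1$. In the next three steps, probabilities and expectations refer to the remaining variables $\xi_{j,z}$, $z\in\Gamma_j$.

Whatever the values of these variables in the unit ball, $Y+X_j$ maps $M$ into $U_2$, where $\pi$ is Lipschitz. So $f$ is defined, and the non-random map $f_0=\pi\circ Y$ satisfies
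\begin{equation}\label{E:f0}
\dist(f(x),f_0(x))\leq C_0a\;\hbox{ and }\;\dist(f_0(x),f_0(x'))\leq C\dist(x,x')^\alpha.
\end{equation}
Put
\[
S=\sup\bigl\{t^{-d}\,m\bigl(f_0^{-1}(B(y,t))\bigr)\mid y\in M,\ t\geq a\bigr\}.
\]
This number does not depend on the $\xi_{j,z}$, and
\begin{equation}\label{E:S}
c\leq S\leq CS_n.
\end{equation}
For the first inequality, take $t=\diam M$. For the second one, note that $f_0^{-1}(B(y,t))\subseteq f^{-1}(B(y,(1+C_0)t))$, and that the cells of $\cP_n$ meeting the latter ball have total measure at most $Ct^d$, as $\rho\leq a\leq t$.

For $R\in\cP_n\cup\cP_{n+1}$, let
\[
W_R=\{x\in M\mid\dist(f_0(x),R)\leq C_0a\}.
\]
Only points of $W_R$ can be mapped into $R$ by $f$. By the definition of $S$,
\begin{equation}\label{E:W}
m(W_R)\leq CSa^d.
\end{equation}

\smallskip
\noindent{\em The mean.} For $y\in U_2$ and a random vector $\xi$ with density $\chi$, the point $\pi(y+a\xi)$ has a density on $M$ that is bounded by $Ca^{-d}$ and has Lipschitz constant at most $Ca^{-d-1}$. To see this, cover $U_2$ by finitely many charts in which $\pi$ is a coordinate projection. The density of $y+a\xi$ is $O(a^{-N})$, its gradient is $O(a^{-N-1})$, and its support meets each fiber in a set of volume $O(a^{N-d})$. Integration along the fibers gives both bounds.

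For $x\in M$, choose $z$ with $\psi_{j,z}(x)=1$. Given all the variables other than $\xi_{j,z}$, the point $f(x)$ has the form $\pi(y+a\xi_{j,z})$ with $y\in U_2$. Hence $f(x)$ has a density $p_x$ with
\begin{equation}\label{E:px}
p_x\leq Ca^{-d}\;\hbox{ and }\;{\rm Lip}(p_x)\leq Ca^{-d-1}.
\end{equation}
Now
\[
\expval w(R,Q)=\int_Q\Bigl(\frac1{m(R)}\int_Rp_x\,dm\Bigr)dm(x),
\]
and the inner integral vanishes for $x\notin W_R$. For $R$ and $R'$ as in \eqref{E:key}, we have $\diam(R\cup R')\leq C\rho$. So \eqref{E:W}, \eqref{E:px}, and \eqref{E:scales} give
\begin{equation}\label{E:mean}
\sum_{Q\in\cP_{n'}}|\expval w(R,Q)-\expval w(R',Q)|\leq m(W_R\cup W_{R'})\,C\rho\,a^{-d-1}\leq CS\rho^\eta.
\end{equation}

\smallskip
\noindent{\em The expected fluctuation.} For $R\in\cP_n\cup\cP_{n+1}$, put
\[
Z_R=\sum_{Q\in\cP_{n'}}|w(R,Q)-\expval w(R,Q)|.
\]
The points $f(x)$ and $f(x')$ are independent if $\dist(x,x')>4r$. For any $x$ and $x'$, the covariance of the indicators of $f(x)\in R$ and $f(x')\in R$ is at most $\prob(f(x)\in R)$. Therefore, by \eqref{E:W} and \eqref{E:px},
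\[
\sum_{Q\in\cP_{n'}}\Var w(R,Q)\leq\frac{Cr^d}{m(R)^2}\int_{W_R}\prob(f(x)\in R)\,dm(x)\leq\frac{CSr^d}{m(R)}\leq CS\Bigl(\frac r\rho\Bigr)^d.
\]
Only the cells $Q$ that meet $W_R$ contribute to $Z_R$. By \eqref{E:f0} and $\rho\leq a\leq\delta^\alpha$, the map $f_0$ sends all of them into one ball of radius $C\delta^\alpha$. So their total measure is at most $CS\delta^{\alpha d}$, and their number is at most $CS\delta^{(\alpha-1)d}$. By the Cauchy--Schwarz inequality and \eqref{E:scales},
\begin{equation}\label{E:EZ}
\expval Z_R\leq CS\Bigl(\frac{\delta^{\alpha-1}r}{\rho}\Bigr)^{d/2}\leq CS\rho^\eta.
\end{equation}

\smallskip
\noindent{\em Concentration.} A change of $\xi_{j,z}$ alters $f$ only on $B(z,2r)$. So it changes $Z_R$ by at most
\[
b_z=\frac{m(W_R\cap B(z,2r))}{m(R)}.
\]
The balls $B(z,2r)$, $z\in\Gamma_j$, have bounded overlap. Hence, by \eqref{E:W} and \eqref{E:scales},
\[
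\sum_zb_z^2\leq\frac{Cr^d\,m(W_R)}{\rho^{2d}}\leq CS\Bigl(\frac{ra}{\rho^2}\Bigr)^d\leq CS\rho^{3\eta}.
\]
McDiarmid's inequality and $S\geq c$ give
\begin{equation}\label{E:conc}
\prob(Z_R>\expval Z_R+S\rho^\eta)\leq\exp(-c\rho^{-\eta}).
\end{equation}

\smallskip
\noindent{\em All scales at once.} The bound \eqref{E:conc} is uniform in the variables on which we conditioned. There are at most $C2^{nd}$ cells $R$, and $\sum_n2^{nd}\exp(-c2^{\eta n})<\infty$. By the Borel--Cantelli lemma and \eqref{E:EZ}, almost surely on $\Omega_0$, we have $Z_R\leq CS\rho^\eta$ for all large $n$ and all $R\in\cP_n\cup\cP_{n+1}$. Together with \eqref{E:mean} and \eqref{E:S}, this proves \eqref{E:key}.

Fix an outcome for which \eqref{E:key} holds for all large $n$; constants may now depend on it. Taking $R\in\cP_n$ and $R'\in\cP_{n+1}$ with $R'\subseteq R$, we get
\[
S_{n+1}\leq(1+C2^{-\eta n})S_n.
\]
So the sequence $(S_n)$ is bounded. Each open set is a countable disjoint union of cells, hence $f_*m\leq Cm$. After enlarging $C$, inequality \eqref{E:key} holds for all $n\geq1$ and without the factor $S_n$.

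Let $\varphi\in V_{n'}$ and $k\geq n$. Then $\varphi\in V_{k'}$, and the average of $L\varphi$ over a cell $R$ is $\sum_{Q\in\cP_{k'}}\varphi(Q)\,w(R,Q)$. Thus \eqref{E:key}, with $k$ in place of $n$, gives
\begin{align*}
|E_{k+1}L\varphi(y)-E_kL\varphi(y)|&\leq C2^{-\eta k}\|\varphi\|_\infty\;\hbox{ for all }y,\\
|E_kL\varphi(y)-E_kL\varphi(y')|&\leq C2^{-\eta k}\|\varphi\|_\infty\;\hbox{ if }\dist(y,y')\leq2^{-k}.
\end{align*}
By the first line, $E_kL\varphi$ converges uniformly to a version of $L\varphi$, with error at most $C2^{-\eta k}\|\varphi\|_\infty$. By the second line, this version is continuous and satisfies \eqref{E:spread}.
\end{proof}

With both claims established, the theorem is proved.
\end{proof}

\section{Further observations}\label{S:further}

We add three complements to Theorem~\ref{T:main} and then indicate its limits.

\subsection{Iterating one Brownian path}

In \cite{CK} and \cite{KS}, a new Brownian motion is used at each step. Here we compose a single two-sided Brownian motion $B$ with itself. Almost surely, there is $b\in\N$ with $|B(t)|\leq\max(|t|,b)/2$ for all $t$. Then $B$ maps $M=[-b,b]$ into itself, and every orbit enters $M$.

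\begin{lemma}
Almost surely, the restriction of $B$ to $M$ is spreading.
\end{lemma}

\begin{proof}
It is enough to prove the required estimates on $[-b,b]$ for each fixed $b\in\N$. Let $\cP_n$ consist of dyadic intervals of length $2^{-n}$. For an interval $Q$, the function $L1_Q$ is the local time $\ell_Q$ accumulated during $Q$. It is continuous and compactly supported. In particular, $L1$ is bounded.

The random variable $[\ell_{[0,1]}]_{1/3}$ has moments of all orders \cite{BY}. By scaling, if $Q$ has length $\delta$, then $[\ell_Q]_{1/3}$ has the law of $\delta^{1/3}[\ell_{[0,1]}]_{1/3}$. Put $\epsilon=1/100$. By the Borel--Cantelli lemma and H\"older continuity of $B$, there is almost surely $C$ such that
\[
[\ell_Q]_{1/3}\leq C\delta^{1/3-\epsilon}\;\hbox{ and }\;\diam B(Q)\leq C\delta^{1/2-\epsilon}
\]
for every cell $Q$, where $\delta$ is its length. The cells of length $\delta$ with $\ell_Q(y)\neq0$ are mapped to within $C\delta^{1/2-\epsilon}$ of $y$. As $L1$ is bounded, there are at most $C\delta^{-1/2-\epsilon}$ of them. Take $\theta=3/2$ and $\delta=2^{-n'}$. For $\varphi\in V_{n'}$ and $|y-y'|\leq2^{-n}$, we get
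\[
|L\varphi(y)-L\varphi(y')|\leq C2^{-n/3}\delta^{-1/6-2\epsilon}\|\varphi\|_\infty\leq C2^{-n/20}\|\varphi\|_\infty.\qedhere
\]
\end{proof}

So a Brownian path has finitely many physical measures, and their basins cover almost all of $\R$. The sets $A_i$ from Theorem~\ref{T:main}(iii) are non-degenerate intervals. They are the counterparts of the canonical intervals of \cite{KS}.

The indecomposability argument of \cite{KS} carries over as well. Suppose that the inverse limit of $A_i$ with the bonding map $B^p$ is the union of two subcontinua. For one of them, infinitely many coordinate projections contain the same half $J$ of $A_i$. Since $B^{pk}(J)\to A_i$, all its projections equal $A_i$, so it is the whole inverse limit.

\subsection{Smoothness of the densities}

For $\alpha=0$, the conclusion of Theorem~\ref{T:main}(i) can be strengthened.

\begin{lemma}
The physical measures of a prevalent continuous map of $M$ have $C^\infty$ densities.
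\end{lemma}

\begin{proof}
Let $0<H<d/(8N)$. For a frequency $\omega$ in the dual group of $G$ with $|\omega|\geq2$, put $n=\lceil(2H)^{-1}\log_2|\omega|\rceil$ and
\[
D_F(\omega)=\sum_{Q\in\cP_n}\Bigl|\int_Qe^{2\pi i\omega\cdot F}\,dm\Bigr|.
\]
Let $X$ be as in \eqref{E:X}. For $x\neq x'$, take the least $j\geq1$ with $3\cdot2^{-j}\leq\dist(x,x')$. There is $z\in\Gamma_j$ with $\psi_{j,z}(x)=1$ and $\psi_{j,z}(x')=0$. Since $\hat\chi$ decays faster than any power,
\[
\bigl|\expval e^{2\pi i\omega\cdot(X(x)-X(x'))}\bigr|\leq|\hat\chi(2^{-Hj}\omega)|\leq C\bigl(1+|\omega|^{1/H}\dist(x,x')\bigr)^{-d-1}.
\]
So, for each continuous $F$, the term of $D_{F+X}(\omega)$ indexed by $Q$ has second moment at most $Cm(Q)|\omega|^{-d/H}$. Summing over $Q$, we get $\expval D_{F+X}(\omega)\leq C|\omega|^{-d/(4H)}$. Hence the Borel condition
\begin{equation}\label{E:fourier}
\int_{|\omega|\geq2}|\omega|^{d/(8H)}D_F(\omega)\,d\omega<\infty
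\end{equation}
holds outside a Haar null set.

Take $F$ that satisfies \eqref{E:fourier} along a fixed sequence $H\to0$ and for which $\pi\circ F$ is spreading. Comparing $g_i$ with $E_ng_i$, we bound the Fourier transform of $F_*(g_im)$ by
\[
C\|g_i\|_\eta\bigl(|\omega|^{-\eta/(2H)}+D_F(\omega)\bigr).
\]
As $H$ is arbitrarily small, this transform is integrable against every positive power of $|\omega|$. So $F_*(g_im)$ has a smooth density with compact support in $U$. Its image under the submersion $\pi$ is $g_{\sigma(i)}m$, hence $g_{\sigma(i)}$ is smooth.
\end{proof}

\subsection{Ulam's approximation}

Ulam \cite{Ul} proposed to compute an invariant density as the limit of densities $h_n\in V_n$ that solve the finite linear systems $E_nLh_n=h_n$, and he conjectured that this scheme converges. Li \cite{Li} proved convergence for piecewise smooth, sufficiently expanding maps of the interval.

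The scheme works for each spreading map, and so for a prevalent $C^\alpha$ map. Indeed, the density $u_n=Lh_n$ lies in $C^\eta$ and satisfies $u_n=LE_nu_n$. By \eqref{E:contract},
\[
\|u_n\|_\eta\leq C_1^{1/(1-\lambda)}.
\]
Hence $(u_n)$ is precompact in the uniform norm, and $h_n-u_n=E_nu_n-u_n$ tends to $0$ uniformly. Each accumulation point of $(h_n)$ is therefore an invariant density. If there is only one physical measure, then $h_n$ converges uniformly to its density.

\subsection{Comments on the scope of the theorem}

{\bf 1.} The number of physical measures cannot be bounded. The maps that send each of $k$ given disjoint closed balls into its own interior form a non-empty open set. The spreading maps in this set have at least $k$ physical measures.

{\bf 2.} The range $\alpha<1$ in Theorem~\ref{T:main} is optimal. In the Lipschitz topology, all maps near a constant map are contractions, and the physical measure of a contraction is a point mass. This does not bear on finitude for $r\geq1$, about which our method says nothing.

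{\bf 3.} Our attractors are attractors in the measure theoretic sense of Milnor \cite{Mi}. We have not shown that they have trapping neighborhoods. Accordingly, if there are several physical measures, Theorem~\ref{T:main}(iv) does not say that each of them separately is a limit of stationary measures. Nor have we addressed the persistence of individual basins under perturbation of the map, which is a further part of the program in \cite{P00}. We do not know whether these stronger forms of stability are prevalent in $C^\alpha$.

\end{document}
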